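# Every algebraic number ≥ 2 is a Lovász number, and exact Lovász numbers are as hard as semidefinite programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lovász numbers of finite graphs are exactly 1 and the real algebraic numbers that are at least 2. For each fixed algebraic $k>2$, deciding whether an unweighted graph has Lovász number at most $k$ is polynomial-time equivalent to general semidefinite feasibility. The same holds for vector $k$-colourability, for positive semidefinite matrix completion with a single off-diagonal value, and for Euclidean distance matrix completion with distances 1 and 2. The proofs use the iterated stresses of Connelly and Gortler to construct graphs with prescribed behaviour.

## 1. Introduction

Graphs are finite, simple and have at least one vertex. For $0<c\le1$, a *$c$-colouring* of $G$ assigns unit vectors $x_v$, in any dimension, to the vertices so that $\langle x_u,x_v\rangle\le -c$ on every edge. It is *strict* if equality holds on every edge.

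The vector chromatic number $\chi_v(G)$ is the least $k\ge2$ for which $G$ has a $\frac1{k-1}$-colouring. Define $\bar\vartheta(G)$ in the same way with strict colourings. Both numbers are 1 for edgeless graphs, and $\chi_v\le\bar\vartheta$. Karger, Motwani and Sudan [KMS] showed that $\bar\vartheta(G)=\vartheta(\overline G)$, the Lovász number [Lo] of the complement.

Let **SDF** denote exact semidefinite feasibility: given rational symmetric matrices $A_i$ and rationals $\beta_i$, is there a real $Y\succeq0$ with $\langle A_i,Y\rangle=\beta_i$ for all $i$? A problem is *SDF-complete* if it is polynomial-time many-one equivalent to SDF in the Turing model.

### Previous results

*Values.* Lovász numbers are algebraic. Kneser graphs give every rational number $\ge2$, and odd cycles give certain trigonometric values [Lo]. The set of values is closed under sums and products [Kn]. Formulas are known for a few other families, such as powers of cycles [BPT]. To our knowledge, the set of values had not been determined.

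*Complexity.* The Lovász number can be approximated to error $\varepsilon$ in time polynomial in $|G|$ and $\log(1/\varepsilon)$ [GLS]. This does not decide whether $\vartheta(G)\le3$, and we know of no earlier hardness result for that question.

SDF is not known to be in NP, and it lies in NP if and only if it lies in coNP [Ra]. Arithmetic circuit comparison (PosSLP) [TV] and simple stochastic games [BLS] reduce to it.

The complexity of positive semidefinite and Euclidean distance matrix completion, without a rank constraint, is a long-standing question. Laurent [La] gave polynomial-time cases, and Fomin et al. [FGRS] record the distance version as open in 2026.

The closest result is due to Bhardwaj, Chen and Narayanan [BCN]. They show that it is SDF-complete to decide whether a given cut is the *unique* optimum of the Max-Cut relaxation, even for unweighted graphs. In their instances the optimal value is known.

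### New results

**Theorem A.** A real number $k$ is the Lovász number of a graph if and only if $k=1$, or $k\ge2$ and $k$ is algebraic. For each such $k$ there is a graph with $\chi_v=\bar\vartheta=k$.

**Theorem B.** Fix an algebraic number $k>2$. Each of the questions "$\vartheta(G)\le k$?", "$\vartheta(G)=k$?" and "$\chi_v(G)\le k$?" is SDF-complete.

The range of $k$ is natural: $\chi_v(G)\le2$ and $\bar\vartheta(G)\le 2$ each say that $G$ is bipartite.

**Corollary C.** The following problems are SDF-complete.

1. Positive semidefinite completion of a partial matrix with unit diagonal whose specified off-diagonal entries all equal $-c$, for any fixed rational $c\in(0,1)$.
2. Euclidean distance matrix completion in unrestricted dimension, with all specified distances in $\{1,2\}$.

These results identify the complexity of the problems with that of SDF. They do not decide whether SDF is in P.

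The next theorem shows that computing polynomially many digits cannot decide the threshold question. The *singularity degree* of a feasible semidefinite system is the least number of facial reduction steps needed to make it strictly feasible.

**Theorem D.** Fix an algebraic $k>2$. For every $L\ge1$ there are graphs $G_L,G_L'$ with $O(L)$ vertices such that:

1. $k<\chi_v(G_L)\le\bar\vartheta(G_L)\le k+O(2^{-2^L})$;
2. $\bar\vartheta(G'_L)=k$, and the system defining the Gram matrices of its optimal strict colourings has singularity degree at least $L$.

Tanigawa [Ta] obtained linear singularity degree for completion problems whose specified entries may be chosen freely. In part 2 all specified off-diagonal entries are equal.

All these results follow from one construction.

**Theorem E (bars).** Let $c\in(0,1)$ be algebraic and $r\in(-1,1)$ rational. There is a graph with distinct vertices $u,w$ that has a strict $c$-colouring, and in which every $c$-colouring satisfies $\langle x_u,x_w\rangle=r$.

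This resembles Maehara's theorem on algebraic distances in rigid planar unit-distance graphs [Ma]. Here, however, no bound on the dimension is available to create rigidity.

### Method

Connelly and Gortler [CG] certify rigidity in stages, a form of the facial reduction of Borwein and Wolkowicz [BW]. A positive semidefinite stress with zero energy confines all solutions to a linear subspace. Further stresses then need to be valid only on that subspace. We use this mechanism to build bars (Section 5) and to impose linear equations on inner products (Section 6).

The main difficulty is to obtain a first stress with energy exactly zero when $c$ is irrational. We build one-sided constraints (Sections 2 and 3). By controlling their Galois conjugates, we find a rational convex combination of their values that is itself rational (Section 4).

We use throughout a consequence of the Tarski–Seidenberg theorem: a finite optimal value of a semidefinite program with algebraic data is algebraic.

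## 2. Cables, struts and hubs

Fix an algebraic $c\in(0,1)$. A *gadget* is a graph with two distinct terminals $u,w$. Define two sets of real numbers.

- $a\in\mathcal C$ if some gadget has $\langle x_u,x_w\rangle\ge a$ in every $c$-colouring, with equality in some strict $c$-colouring.
- $s\in\mathcal S$ if some gadget has $\langle x_u,x_w\rangle\le -s$ in every $c$-colouring, with equality in some strict $c$-colouring.

A single edge shows that $c\in\mathcal S$.

A *tensegrity* is a finite system of constraints on pairs of distinct unit-vector variables. Each constraint is a *cable* $\langle x,y\rangle\ge a$ of value $a\in\mathcal C$, or a *strut* $\langle x,y\rangle\le-s$ of value $s\in\mathcal S$.

Replacing each constraint by a fresh copy of its gadget gives a graph. Every $c$-colouring of this graph restricts to a solution of the tensegrity. Conversely, a solution in which all constraints are tight extends to a strict $c$-colouring. Indeed, in a large enough dimension, two pairs of unit vectors with equal inner products differ by an isometry. We call this construction *substitution*.

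**Lemma 1.** If $u,w$ are distinct variables of a feasible tensegrity, then $\min\langle u,w\rangle\in\mathcal C$ and $-\max\langle u,w\rangle\in\mathcal S$.

*Proof.* Take an optimal solution and delete the constraints that are not tight at it. The problem is convex in the Gram matrix, so the solution remains optimal. Now substitute. ∎

**Lemma 2.** Let $\alpha,\beta\ge0$ with $\alpha+\beta\le\pi$. If $\cos\alpha$ and $\cos\beta$ are both in $\mathcal C$ or both in $\mathcal S$, then $\cos(\alpha+\beta)\in\mathcal C$. If one is in each set, then $\cos(\alpha+\beta)\in\mathcal S$.

*Proof.* Apply Lemma 1 to a path of two constraints. After changing the signs of suitable vectors, the bound is the spherical triangle inequality. It is attained on a great circle. ∎

### Cube graphs

Let $V_n=\{v\in\{\pm1\}^n:\prod_a v_a=1\}$, a group under coordinatewise multiplication. Let $\mu\in(0,1]$ be rational, and take $n$ such that $(1+\mu)n/2$ is an even integer. Then
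$$\Gamma_\mu=\Big\{g\in\{\pm1\}^n:\sum_a g_a=-\mu n\Big\}\subseteq V_n .$$
Let $H_\mu$ be the graph joining $v$ to $vg$ for $g\in\Gamma_\mu$. Let $A_\mu$ be its adjacency matrix divided by its degree.

The characters $\chi_S(v)=\prod_{a\in S}v_a$, with $S$ taken up to complementation, form an eigenbasis of $A_\mu$. The eigenvalue of $\chi_S$ is $\kappa(|S|)=\mathbb E_{g\in\Gamma_\mu}\chi_S(g)$. Thus $\kappa(0)=1$, $\kappa(1)=-\mu$ and $\kappa(n-j)=\kappa(j)$.

Estimates like the following are known from work on Max-Cut; see Alon and Sudakov [AS]. We include a proof.

**Lemma 3.** If $\mu<1$ and $n$ is large enough, then $|\kappa(j)|<\mu$ for $2\le j\le n-2$.

*Proof.* Multiplying $\chi_S(g)$ by $\sum_a g_a$ and averaging gives
$$-\mu n\,\kappa(j)=j\,\kappa(j-1)+(n-j)\,\kappa(j+1).$$
Hence $\kappa(2)=(\mu^2n-1)/(n-1)$, which has modulus less than $\mu$ for large $n$. Put $\gamma=(1-\mu)/2$. For $2\le j\le\gamma n$, induction gives
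$$|\kappa(j+1)|<\mu\,\frac{\mu n+j}{n-j}\le\mu .$$

It remains to treat $\gamma n\le j\le n/2$. Generate $g$ by choosing $\gamma n$ disjoint pairs of coordinates at random. Put $+1$ at a random member of each pair and $-1$ everywhere else. If some pair has exactly one member in $S$, then the conditional mean of $\chi_S(g)$ is zero.

Fix $\ell$ with $(1-\gamma/2)^\ell<\mu$. Given the earlier pairs, each of the first $\ell$ pairs is split by $S$ with probability at least $2(j-2\ell)(n-j-2\ell)/n^2$. This is at least $\gamma/2$ for large $n$. So $|\kappa(j)|\le(1-\gamma/2)^\ell<\mu$. ∎

From now on, $n$ is large and divisible enough for the finitely many values of $\mu$ in use.

On functions of mean zero, $A_\mu$ has norm at most $\mu$; for $\mu=1$ this is trivial. So if $(y_v)$ and $(z_v)$ are families of unit vectors with means $m$ and $m'$, then
$$\mathbb E_{v\in V_n,\,g\in\Gamma_\mu}\langle y_v,z_{vg}\rangle\ \ge\ \langle m,m'\rangle-\mu\sqrt{1-|m|^2}\sqrt{1-|m'|^2}. \tag{1}$$
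The unit vectors $\xi_v=v/\sqrt n$ have mean zero and inner product $-\mu$ on every edge of $H_\mu$.

### Hubs

Let $s\in\mathcal S$, and let $h$ be rational with $0<s<h<1$. A *hub* is the tensegrity with a strut of value $s$ on every edge of $H_h$. Its *value* is
$$\rho=\frac{h-s}{1+h}.$$
By (1), the mean $m$ of its vectors satisfies $-s\ge|m|^2-h(1-|m|^2)$, that is, $|m|^2\le\rho$. Conversely, every $m$ with $|m|^2=\rho$ occurs: take $y_v=m+\sqrt{1-\rho}\,\xi_v$, with the $\xi_v$ in new orthogonal dimensions. We also regard a single variable as a hub of value 1.

To *join* two hubs by a constraint is to impose that constraint on all pairs of variables, one from each hub. The means then satisfy the constraint. In the realization just described, this condition on the means is also sufficient.

## 3. Two rules and a small strut

**Lemma 4.** Let $\rho$ be the value of a hub.

**(a)** If $x\in\mathcal C\cup\mathcal S$ and $0<x<\sqrt\rho$, then $2x^2/\rho-1\in\mathcal C$.

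**(b)** Let $a,d\in\mathcal C$ and $s\in\mathcal S$, with $a+s>0$ and $|d|<\rho$. Put
$$t=\frac{(a+s)^2}{\rho-d}-1 .$$
If $(a-s)^2<(1-t)(\rho+d)$, then $t\in\mathcal S$.

*Proof.* (a) Join $u$ and $w$ to the hub by the constraint of value $x$. Then $|\langle u+w,m\rangle|\ge2x$, so $|u+w|^2\ge4x^2/\rho$. This is the required bound. Equality holds for
$$u,w=\frac x\rho\,m\pm\sqrt{1-x^2/\rho}\;e,$$
where $|m|^2=\rho$ and $e$ is a new orthogonal unit vector. For a strut, negate both $u$ and $w$.

(b) Take two copies of the hub, with means $m,m'$, joined by the cable $d$. Join $u$ to the first by the cable $a$ and to the second by the strut $s$. Join $w$ in the opposite way. Then
$$\langle u-w,m-m'\rangle\ge2(a+s),\qquad |m-m'|^2\le2(\rho-d).$$
So $|u-w|^2\ge2(1+t)$, that is, $\langle u,w\rangle\le-t$.

For equality, take pairs $(p,p')$ and $(q,q')$ in orthogonal subspaces, with the positive semidefinite Gram matrices
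$$\frac12\begin{pmatrix}1-t&a-s\\a-s&\rho+d\end{pmatrix},\qquad \frac12\begin{pmatrix}1+t&a+s\\a+s&\rho-d\end{pmatrix}.$$
Set $u,w=p\pm q$ and $m,m'=p'\pm q'$. Lemma 1 completes both parts. ∎

**Lemma 5.** The set $\mathcal S$ contains an algebraic number in $(0,\frac14)$.

*Proof.* Write $c=\cos\varphi$ with $0<\varphi<\pi/2$. Let $j\ge1$ be the largest integer with $j\varphi<\pi/2$. By Lemma 2, $x=\cos j\varphi$ lies in $\mathcal C\cup\mathcal S$. Also $0<x\le\sin\varphi$, so $\mu_0=c/\sqrt{1-x^2}$ is at most 1.

Choose a rational $\mu\in[\mu_0,1]$. Take a hub $(y_v)$ built from the strut $c$, with value $\rho<\min(c^2,x^2)$. Add variables $(z_v)_{v\in V_n}$, with a strut $c$ between $y_v$ and $z_{vg}$ for all $v$ and all $g\in\Gamma_\mu$. Connect two more variables $u,w$ to every $z_v$ by the constraint of value $x$.

By (1), the mean $m'$ of the $z_v$ satisfies
$$|m'|^2\le R:=1-(c-\sqrt\rho)^2/\mu^2 .$$
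As in Lemma 4(a), this gives $\langle u,w\rangle\ge2x^2/R-1$. This bound tends to 1 as $\rho\to0$ and $\mu\to\mu_0$.

We next find a solution with $u\ne w$. Let $e,e'$ be orthonormal and orthogonal to all $\xi_v$. Put
$$y_v=-\sqrt\rho\,e+\sqrt{1-\rho}\,\xi_v,\qquad z_v=x_1e+\sqrt{1-x_1^2}\,\xi_v .$$
For $x_1=x$ we have
$$\langle y_v,z_{vg}\rangle\le-x\sqrt\rho-c\sqrt{1-\rho}<-c,$$
because $x\sqrt\rho>\rho$ and $\sqrt{1-\rho}\ge1-\rho$. So these struts also hold for some $x_1$ slightly larger than $x$. Take $u,w=(x/x_1)e\pm\sqrt{1-x^2/x_1^2}\,e'$, and negate both if the constraint of value $x$ is a strut.

By Lemma 1, $\mathcal C$ therefore contains algebraic numbers $\cos\alpha$ with $\alpha>0$ arbitrarily small. Take $\alpha<\frac14$, and let $\ell\ge0$ be the largest integer with $\varphi+\ell\alpha<\pi/2$. By Lemma 2, $\cos(\varphi+\ell\alpha)\in\mathcal S$. This number is algebraic and lies in $(0,\sin\alpha]$. ∎

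## 4. A rational average of struts

**Proposition 6.** There are $s_1,\dots,s_N\in\mathcal S\cap(0,1)$ and positive rationals $\lambda_i$ with sum 1 such that $\sum_i\lambda_is_i$ is rational.

*Proof.* Let $b\in\mathcal S\cap(0,\frac14)$ be algebraic. If $b$ is rational, take $N=1$. Otherwise let $K=\mathbb Q(b)$, and write
$$K\otimes_{\mathbb Q}\mathbb R=\mathbb R\times B .$$
The first factor is the given real embedding. The algebra $B$ has one factor $\mathbb R$ for each other real embedding and one factor $\mathbb C$ for each conjugate pair of complex embeddings.

Write $(x,x^*)$ for the image of $x\in K$. Real scalars act diagonally on $B$, and an element of $B$ is invertible when all its coordinates are nonzero. The coordinates of $b^*$ are conjugates of $b$, and none equals $b$ or $-1$.

Let $\widehat{\mathcal C}$ and $\widehat{\mathcal S}$ be the closures of the images of $\mathcal C\cap K$ and $\mathcal S\cap K$ in $\mathbb R\times B$. For $(s,\tilde s)\in\widehat{\mathcal S}$ and a *real* $h$ with $0<s<h<1$, call
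$$(\rho,\tilde\rho)=\Big(\frac{h-s}{1+h},\ \frac{h-\tilde s}{1+h}\Big)$$
a *limit hub built from* $(s,\tilde s)$. Every $\rho\in(0,\frac{1-s}2)$ occurs, with $h=(s+\rho)/(1-\rho)$. We also allow the hub $(1,1)$.

The formulas of Lemma 4 are rational, and the inequalities it assumes are strict. Approximating all inputs, with $h$ approximated by rationals, gives two rules.

**(A)** If $(x,\tilde x)\in\widehat{\mathcal C}\cup\widehat{\mathcal S}$, $0<x<\sqrt\rho$, and $\tilde\rho$ is invertible, then
$$\big(2x^2/\rho-1,\ 2\tilde x^2/\tilde\rho-1\big)\in\widehat{\mathcal C}.$$

**(B)** Let $(a,\tilde a),(d,\tilde d)\in\widehat{\mathcal C}$ and $(s,\tilde s)\in\widehat{\mathcal S}$. If the first coordinates satisfy the inequalities of Lemma 4(b), and $\tilde\rho-\tilde d$ is invertible, then
$$\big(t,\ (\tilde a+\tilde s)^2/(\tilde\rho-\tilde d)-1\big)\in\widehat{\mathcal S}.$$

We study the elements of $B$ over which the first coordinate can be chosen freely:
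$$P=\{p\in B:(-1,1)\times\{p\}\subseteq\widehat{\mathcal C}\},\qquad W=\{q\in B:(0,1)\times\{q\}\subseteq\widehat{\mathcal S}\}.$$
The aim is to show that $\operatorname{conv}W=B$.

**Step 1: $P$ is nonempty.** Limit hubs built from $(b,b^*)$ realize every $\rho\in(0,\frac38)$. Lemma 4(a), with $x=b$ and hub values in $(b^2,2b^2)$, shows that $\mathcal C\cap K$ is dense in $(0,1)$.

We can therefore choose $x\in\mathcal C\cap K\cap(0,\frac14)$ such that $h_0=(b+2x^2)/(1-2x^2)$ is not a conjugate of $b$. Apply (A) to $(x,x^*)$, using the limit hub built from $(b,b^*)$ with $\rho=2x^2/(1+\varepsilon)$. Its parameter $h$ tends to $h_0$ as $\varepsilon\to0$. We obtain points $(\varepsilon,z_\varepsilon)\in\widehat{\mathcal C}$ for all small $\varepsilon>0$, and $z_\varepsilon$ converges to some $z\in B$.

Fix $t\in(-1,1)$. Apply (A) to $(\varepsilon,z_\varepsilon)$, using the limit hub built from $(b,b^*)$ with $\rho=2\varepsilon^2/(1+t)$. The first coordinate of the result is $t$. As $\varepsilon\to0$ we have $h\to b$, so $\tilde\rho$ tends to the invertible element $(b-b^*)/(1+b)$. The limit does not depend on $t$. Hence
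$$p_0=\frac{2z^2(1+b)}{b-b^*}-1\in P .$$

**Step 2: a curve in $P$.** Let $\zeta\in P$, and let $h\in(b,1)$ not be a conjugate of $b$. Take the limit hub built from $(b,b^*)$ with parameter $h$. Applying (A) to $(\sqrt{\rho(1+t)/2},\zeta)$ for every $t\in(-1,1)$ gives
$$F(\zeta,h):=\frac{2\zeta^2(1+h)}{h-b^*}-1=2\zeta^2-1+\frac{2\zeta^2(1+b^*)}{h-b^*}\in P. \tag{2}$$
Each coordinate of $F(p_0,h)$ is either constantly $-1$ or an injective function of $h$. So $P$ contains an invertible element. Fix such an element $\zeta$, and put $p(h)=F(\zeta,h)$. Every coordinate of $p(h)$ is an injective function of $h$.

**Step 3: $W$ contains an invertible element.** Choose $p_1=p(h_1)$ with $1-p_1$ invertible. For $t\in(0,1)$, apply (B) with the hub $(1,1)$ and
$$(s,\tilde s)=(b,b^*),\qquad (a,\tilde a)=(b,p(h)),\qquad (d,\tilde d)=\Big(1-\frac{4b^2}{1+t},\,p_1\Big).$$
The inequalities hold because $a=s>0$ and $0<d<1$. The first coordinate of the result is $t$. Thus
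$$(p(h)+b^*)^2/(1-p_1)-1\in W.$$
Each coordinate of this element vanishes for at most two values of $h$. We may therefore fix an invertible $q_0\in W$.

**Step 4: two linear rules.** We claim that
$$q\in W,\ q\text{ invertible}\ \Longrightarrow\ -1-2q\in P, \tag{3}$$
$$p\in P,\ q\in W,\ p+q\text{ invertible}\ \Longrightarrow\ -1-p-q\in W. \tag{4}$$
In both cases we use limit hubs built from $(\varepsilon,q)$ with $\rho=O(\varepsilon^2)$. As $\varepsilon\to0$, we have $h\to0$ and $\tilde\rho\to-q$.

For (3), fix $t\in(-1,1)$ and apply (A) to $(\varepsilon,q)$ with $\rho=2\varepsilon^2/(1+t)$. The result tends to $(t,-2q-1)$.

For (4), fix $t\in(0,1)$ and apply (B) with $\rho=4\varepsilon^2/(1+t)$ and
$$(a,\tilde a)=(\varepsilon,p),\qquad(s,\tilde s)=(\varepsilon,q),\qquad(d,\tilde d)=(0,p).$$
Here $\tilde\rho-\tilde d\to-(p+q)$, so the result tends to $(t,-(p+q)-1)$.

**Step 5: $\operatorname{conv}W=B$.** Put $\delta(h)=p(h)+1+2q_0$, and let $q_j=q_0-j\,\delta(h)$ for $j\in\mathbb Z$. Call $h$ *good* if $q_j$ and $1+q_j$ are invertible for all $j\ne0$. By Step 2, all but countably many $h\in(b,1)$ are good.

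Let $h$ be good. By (4), $q_1=-1-p(h)-q_0$ lies in $W$. Suppose that $q_j,q_{j\mp1}\in W$ and $j\pm1\neq0$. Then (3) and (4) give
$$q_{j\pm1}=-1-(-1-2q_j)-q_{j\mp1}\in W.$$
The sum that must be invertible in (4) is $-1-q_{j\pm1}$. Induction in both directions shows that $q_j\in W$ for every $j$. So $\operatorname{conv}W$ contains the line $q_0+\mathbb R\,\delta(h)$.

The vectors $\delta(h)$ with $h$ good span $B$. To see this, let a real linear functional $\ell$ vanish on all of them. By (2),
$$\ell(\delta(h))=\text{const}+\sum_\sigma\frac{\alpha_\sigma}{h-\sigma},$$
where $\sigma$ runs over the distinct conjugates of $b$ other than $b$. This rational function has infinitely many zeros, so all $\alpha_\sigma$ vanish. Since $2\zeta^2(1+b^*)$ is invertible, $\alpha_\sigma=0$ forces $\ell$ to vanish on the factor of $B$ belonging to $\sigma$. Hence $\ell=0$, and $\operatorname{conv}W=B$.

**Conclusion.** Let $E$ be the image of $\mathcal S\cap K\cap(0,1)$ in $\mathbb R\times B$. Its closure contains $(0,1)\times W$, so the closure of $\operatorname{conv}E$ contains the open set $(0,1)\times B$. A convex set in finite dimension has the same interior as its closure. Hence the image of $\frac12\in K$ is a convex combination of the images of finitely many $s_i\in\mathcal S\cap K\cap(0,1)$.

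In a $\mathbb Q$-basis of $K$, the conditions $\lambda_i\ge0$, $\sum\lambda_i=1$ and $\sum\lambda_is_i=\frac12$ form a rational linear system. It has a real solution, so it has a rational one. Discard the terms with $\lambda_i=0$. ∎

## 5. Bars and the values of the Lovász number

**Proof of Theorem E.** Take $s_i$ and $\lambda_i$ from Proposition 6, and put $\eta=\sum_i\lambda_is_i\in\mathbb Q$. Rational points are dense in the hyperplane $\{\mu\in\mathbb R^N:\sum_i\lambda_i\mu_i=\eta\}$. So there are rationals $\mu_{ij}\in(0,1)$ and real weights $\theta_1,\dots,\theta_J\ge0$ with sum 1 such that
$$\sum_i\lambda_i\mu_{ij}=\eta\quad\text{for all }j,\qquad\sum_j\theta_j\mu_{ij}=s_i\quad\text{for all }i.$$
Choose $n>4$ suitable for all the $\mu_{ij}$, with $(1-r)n/2$ an even integer.

Take one variable $X_v$ for each $v=(v^1,\dots,v^J)\in V_n^J$. For each $i$, put a strut $s_i$ between $X_v$ and $X_{vg}$ whenever $g\in\Gamma^i:=\prod_j\Gamma_{\mu_{ij}}$. The vectors
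$$X_v=\bigoplus_j\sqrt{\theta_j}\,\xi_{v^j}$$
satisfy every strut with equality. So the graph obtained by substitution has a strict $c$-colouring. Now consider an arbitrary solution of the tensegrity.

*First level.* Consider the stress matrix
$$\Omega=\eta I+\sum_i\lambda_i\bigotimes_jA_{\mu_{ij}} .$$
Its eigenvalue on the character $(S_1,\dots,S_J)$ is $\eta+\sum_i\lambda_i\prod_j\kappa_{ij}(|S_j|)$, where $\kappa_{ij}$ gives the eigenvalues of $A_{\mu_{ij}}$. The trivial character has eigenvalue $\eta+1$.

Suppose a character is nontrivial in block $j$. By Lemma 3, the $i$th product has modulus at most $\mu_{ij}$. The inequality is strict unless the character is a single coordinate $v^j_a$, in which case the product is $-\mu_{ij}$. Therefore $\Omega\succeq0$, and its kernel is spanned by the coordinate functions.

The struts give
$$0\le\mathbb E_v\langle X_v,(\Omega X)_v\rangle\le\eta-\sum_i\lambda_is_i=0 .$$
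So every strut is tight, and $X_v=\sum_{j,a}v^j_a\,y_{ja}$ for some vectors $y_{ja}$.

*Second level.* We now use the constraints again on this subspace. Since $n>4$, the products of two distinct coordinates are distinct nontrivial characters. The identity $|X_v|^2\equiv1$ therefore makes the $y_{ja}$ pairwise orthogonal, with $\sum|y_{ja}|^2=1$. Hence
$$\langle X_v,X_{vg}\rangle=\sum_{j,a}g^j_a\,|y_{ja}|^2 .$$
This equals $-s_1$ for every $g\in\Gamma^1$. Given $j$ and $a\ne a'$, choose $g\in\Gamma^1$ with $g^j_a\ne g^j_{a'}$. Exchanging these two entries shows that $|y_{ja}|=|y_{ja'}|$.

Finally, choose $g\in V_n^J$ with $\sum_ag^j_a=rn$ for every $j$. Then $g$ is not the identity, and $\langle X_v,X_{vg}\rangle=r$ in every solution. Take any such pair $X_v,X_{vg}$ as terminals. ∎

**Proof of Theorem A.** Every value of $\bar\vartheta$ is algebraic. It is 1 for an edgeless graph and at least 2 otherwise. A single edge has $\chi_v=\bar\vartheta=2$.

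Let $k>2$ be algebraic. Let $G$ be the graph of Theorem E with $c=1/(k-1)$ and $r=0$. Then $\bar\vartheta(G)\le k$.

If $\chi_v(G)<k$, then $G$ has a $c'$-colouring with $c'>c$. Let $M$ be its Gram matrix. It is also a $c$-colouring, so $M_{uw}=0$. For small $\varepsilon>0$, the matrix $(1-\varepsilon)M+\varepsilon\mathbf 1\mathbf 1^{\mathsf T}$ is the Gram matrix of a $c$-colouring whose $(u,w)$ entry is $\varepsilon$. This contradicts Theorem E. Hence $\chi_v(G)=\bar\vartheta(G)=k$. ∎

## 6. Completeness

Fix an algebraic $k>2$ and put $c=1/(k-1)$. A *bar system* prescribes some inner products between distinct unit-vector variables, with values in
$$\{0,\ \pm\tfrac12,\ \pm\tfrac35,\ \tfrac45\}.$$
Our bar systems always contain a bar of value 0.

Given a bar system $\Phi$, let $G(\Phi)$ be the graph obtained by substituting the six fixed gadgets from Theorem E. Its size is linear in that of $\Phi$. It contains the gadget for $r=0$, so $\chi_v(G(\Phi))\ge k$. Therefore
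$$\begin{aligned}\Phi\text{ solvable}&\ \Longrightarrow\ \chi_v(G(\Phi))=\bar\vartheta(G(\Phi))=k,\\ \Phi\text{ unsolvable}&\ \Longrightarrow\ k<\chi_v(G(\Phi))\le\bar\vartheta(G(\Phi)).\end{aligned}\tag{5}$$

A *register* is a pair of variables, possibly equal, and its value is their inner product. A pair of new variables can hold any value in $[-1,1]$. A repeated variable holds 1, and a bar of value 0 holds 0.

**Lemma 7.** Let $\tau_i=\langle x_i,x_i'\rangle$, for $i=1,\dots,4$, be registers, and let $\epsilon_i\in\{\pm1\}$. There is a set of $O(1)$ new variables and bars that can be satisfied, for given vectors $x_i,x_i'$, exactly when $\sum_i\epsilon_i\tau_i=0$.

*Proof.* Add pairs $y_i,y_i'$. Use bars of value 0 to make $y_i,y_i'$ orthogonal to $x_i,x_i'$, and to $y_j,y_j'$ for $j\ne i$. Add variables $z_i,z_i',z,z'$ with the bars
$$\langle z_i,x_i\rangle=\tfrac35,\quad\langle z_i,y_i\rangle=\tfrac45,\quad\langle z_i',x_i'\rangle=\tfrac45,\quad\langle z_i',y_i'\rangle=-\tfrac35,\quad\langle z_i,z_i'\rangle=0,$$
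$$\langle z,y_i\rangle=\tfrac12,\qquad\langle z',y_i'\rangle=\tfrac{\epsilon_i}2,\qquad\langle z,z'\rangle=0 .$$

*First level.* The bars give $|z_i-\frac35x_i-\frac45y_i|^2=1-2+1=0$. This is a rank-one stress of zero energy, like the collinear triangles of [CG]. The same computation applies to $z_i'$, $z$ and $z'$, so
$$z_i=\frac{3x_i+4y_i}5,\qquad z_i'=\frac{4x_i'-3y_i'}5,\qquad z=\frac12\sum_iy_i,\qquad z'=\frac12\sum_i\epsilon_iy_i'.$$

*Second level.* On this subspace, $\langle z_i,z_i'\rangle=0$ says that $\langle y_i,y_i'\rangle=\tau_i$. The bar $\langle z,z'\rangle=0$ then says that $\sum_i\epsilon_i\tau_i=0$.

Conversely, suppose that this equation holds. Place each pair $y_i,y_i'$ in its own new plane, with inner product $\tau_i$. Define the remaining vectors by the displayed formulas. ∎

**Proof of Theorem B.** We first reduce SDF to solvability of bar systems. By (5) and complementation, this proves hardness of all three questions.

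*Step 1: bounded solutions.* This repeated-squaring step is standard; compare [BCN]. By Porkolab and Khachiyan [PK], there is a polynomial $\pi$ such that a feasible instance of bit size $\ell$ has a solution whose entries have modulus at most $2^{2^L}$, where $L=\pi(\ell)$. Consider the system
$$Y\succeq0,\qquad\langle A_i,Y\rangle=\beta_it_L,\qquad t_0=\tfrac12,\qquad\begin{pmatrix}1&t_j\\t_j&t_{j+1}\end{pmatrix}\succeq0\quad(0\le j<L).$$
Every solution has $t_L>0$, so $Y/t_L$ solves the original instance. If the original instance is feasible, the choice $t_j=2^{-2^j}$ gives a solution with all entries in $[-1,1]$.

Collecting the blocks into one matrix gives rational linear equations on a matrix $Z\succeq0$. If they are solvable, they have a solution with all $Z_{ii}\le1$.

*Step 2: unit vectors.* Substitute $Z_{ij}=\frac14\langle p_i+q_i,\,p_j+q_j\rangle$, where $p_i,q_i$ are unit-vector variables. Every vector of norm at most 1 is the midpoint of two unit vectors. So these matrices are exactly the $Z\succeq0$ with all $Z_{ii}\le1$. Clearing denominators and using a register that holds 1, we obtain homogeneous integer linear equations in registers.

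*Step 3: short equations.* Expand the coefficients in binary, so that an equation reads
$$\sum_{\nu=1}^T\pm2^{e_\nu}\tau_\nu=0 .$$
Let $D=\max_\nu e_\nu+\lceil\log_2T\rceil$. Introduce registers for the numbers $2^{e_\nu-D}\tau_\nu$ by repeated halving, using equations $\tau-\tau'-\tau'=0$. Introduce registers for their signed partial sums, and require the last partial sum to be zero. All these numbers lie in $[-1,1]$.

After padding with zero registers, every equation has the form treated in Lemma 7. This gives, in polynomial time, a bar system that is solvable exactly when the SDF instance is feasible.

*Reduction to SDF.* The condition $\chi_v(G)\le t$ holds exactly when some $M\succeq0$ has $M_{vv}=t-1$ for all $v$ and $M_{uv}\le-1$ on edges. The number $\vartheta(G)$ is both the attained minimum of a rational semidefinite program of polynomial size and the attained maximum of its dual [Lo].

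So each of the conditions $t\ge\chi_v(G)$, $t\ge\vartheta(G)$ and $t\le\vartheta(G)$ is expressed by a rational semidefinite system in $t$ and auxiliary variables. Applying the last two to a fixed graph with Lovász number $k$, given by Theorem A, expresses $t=k$. Conjunctions of these systems express all three questions. ∎

**Proof of Corollary C.** Both problems are semidefinite feasibility problems in a Gram matrix. The first is strict $c$-colourability, which is hard by the reduction above.

For the second, take $c=1/8$. A strict $c$-colouring, scaled by 2, is a placement of the vertices at distance 2 from an extra point, with adjacent vertices at distance 3. Replace each condition $|u-w|=3$ by new points $p,q$ with
$$|u-p|=|p-q|=|q-w|=1,\qquad|u-q|=|p-w|=2 .$$
These conditions force $u,p,q,w$ to be equally spaced on a line. So they can be met exactly when $|u-w|=3$. ∎

## 7. Small gaps and long facial reduction

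We use Sturm's error bound [St]. If a feasible semidefinite system has singularity degree $d$, then positive semidefinite matrices in a bounded set that violate its linear equations by at most $\varepsilon$ lie within $O(\varepsilon^{2^{-d}})$ of the solution set.

**Proof of Theorem D.** Take registers $t_0,\dots,t_L$ on new variables. For each $j<L$, add three variables $x,y,z$, and use Lemma 7 to impose
$$\langle x,y\rangle=\langle y,z\rangle=t_j,\qquad\langle x,z\rangle+1-t_{j+1}-t_{j+1}=0 .$$
Given the first two equations, $\langle x,z\rangle$ ranges over $[2t_j^2-1,1]$. So these conditions can be met exactly when $t_j^2\le t_{j+1}$.

Add the bar $t_L=0$ and call the resulting system $\Phi'$. Add also the bar $t_0=\frac12$ and call that system $\Phi$. Put $G_L'=G(\Phi')$ and $G_L=G(\Phi)$. Both graphs have $O(L)$ vertices.

The system $\Phi'$ is solvable and forces $t_0=0$, so $\Phi$ is unsolvable. By (5), $\bar\vartheta(G_L')=k$ and $\chi_v(G_L)>k$.

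Let $0<\tau\le\frac12$ and $\varepsilon=\tau^{2^L}$. The values $t_j=\tau^{2^j}$ satisfy all of $\Phi'$ except the bar $t_L=0$. Let $u,w$ be the vectors at the ends of that bar. Choose a unit vector $w_0\perp u$ with $|w-w_0|\le2\varepsilon$.

Colour all other gadgets strictly. Colour the last gadget strictly with terminals $u,w_0$, and then put $w$ back in place of $w_0$. The resulting Gram matrix has $t_0=\tau$. It violates only $O(1)$ edge equations, each by at most $2\varepsilon$.

For part 1, take $\tau=\frac12$, so that the extra bar of $\Phi$ also holds. Correcting the violated entries gives a matrix $M$ with unit diagonal, entries $-c$ on all edges, and $M\succeq-C\varepsilon I$, where $C$ depends only on $k$. Then $(M+C\varepsilon I)/(1+C\varepsilon)$ is the Gram matrix of a strict $\frac{c}{1+C\varepsilon}$-colouring. Hence
$$\bar\vartheta(G_L)\le k+C(k-1)\,2^{-2^L}.$$

For part 2, the Gram matrix constructed for $G_L'$ is at distance at least $\tau$ from the solution set. Sturm's bound gives $\tau=O(\tau^{2^{L-d}})$ as $\tau\to0$. Therefore $d\ge L$. ∎

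## References

- [AS] N. Alon, B. Sudakov, Bipartite subgraphs and the smallest eigenvalue, *Combin. Probab. Comput.* 9 (2000).
- [BCN] A. Bhardwaj, C. Chen, V. Narayanan, Optimal cuts and optimal faces of exact Max-Cut semidefinite relaxations, arXiv:2609.36827.
- [BLS] M. Bodirsky, G. Loho, M. Skomra, Reducing stochastic games to semidefinite program feasibility, arXiv:2411.09646.
- [BPT] C. Bachoc, A. Pêcher, A. Thiéry, On the theta number of powers of cycle graphs, arXiv:1103.0444.
- [BW] J. Borwein, H. Wolkowicz, Facial reduction for a cone-convex programming problem, *J. Austral. Math. Soc.* 30 (1981).
- [CG] R. Connelly, S. J. Gortler, Iterative universal rigidity, arXiv:1401.7029.
- [FGRS] F. V. Fomin, P. A. Golovach, M. S. Ramanujan, S. Saurabh, Algorithms for Euclidean distance matrix completion: exploiting proximity to triviality, arXiv:2603.19447.
- [GLS] M. Grötschel, L. Lovász, A. Schrijver, The ellipsoid method and its consequences in combinatorial optimization, *Combinatorica* 1 (1981).
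- [KMS] D. Karger, R. Motwani, M. Sudan, Approximate graph coloring by semidefinite programming, *J. ACM* 45 (1998).
- [Kn] D. E. Knuth, The sandwich theorem, *Electron. J. Combin.* 1 (1994).
- [La] M. Laurent, Polynomial instances of the positive semidefinite and Euclidean distance matrix completion problems, *SIAM J. Matrix Anal. Appl.* 22 (2001).
- [Lo] L. Lovász, On the Shannon capacity of a graph, *IEEE Trans. Inform. Theory* 25 (1979).
- [Ma] H. Maehara, Distances in a rigid unit-distance graph in the plane, *Discrete Appl. Math.* 31 (1991).
- [PK] L. Porkolab, L. Khachiyan, On the complexity of semidefinite programs, *J. Global Optim.* 10 (1997).
- [Ra] M. Ramana, An exact duality theory for semidefinite programming and its complexity implications, *Math. Programming* 77 (1997).
- [St] J. F. Sturm, Error bounds for linear matrix inequalities, *SIAM J. Optim.* 10 (2000).
- [Ta] S. Tanigawa, Singularity degree of the positive semidefinite matrix completion problem, arXiv:1603.09586.
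- [TV] S. Tarasov, M. Vyalyi, Semidefinite programming and arithmetic circuit evaluation, *Discrete Appl. Math.* 156 (2008).
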